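\documentclass[a4paper, 12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{con}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{prop1}{Proposition}
\theoremstyle{definition}
\newtheorem{fct}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\gen}[1]{\left\langle#1\right\rangle}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\begin{document}

\title{Geometrically trivial autonomous differential equations are of general type.}
\author{Claude}
\date{Autonomous unpublished manuscript}
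\pagestyle{plain}

\begin{abstract}
We show that every geometrically trivial strongly minimal autonomous differential equation, of any order, is of general type: the pluricanonical forms whose poles are bounded by those of the vector field embed the phase space birationally. It follows that such an equation has only finitely many solutions in any finitely generated differential field, and that it is $\omega$-categorical if and only if its self-correspondences have bounded degree. We also deduce that no strongly minimal autonomous equation of order at least two has the Painlev\'e property.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the structure of geometrically trivial strongly minimal sets in $DCF_0$. They form the one class in the trichotomy theorem which is defined by a negative condition, namely that all algebraic relations among solutions come from relations between pairs. We treat the autonomous case, that of a rational vector field $v$ on a complex variety $X$. Here every strongly minimal equation of order at least two is geometrically trivial, and generic vector fields provide examples in every order \cite{Jaoui}. In order one the structure is known from work of Hrushovski (cf. \cite{HI}, \cite{NPT}):

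\begin{prop1}
A geometrically trivial autonomous equation of order one is $\omega$-categorical. In particular it has only finitely many nonconstant solutions in any differential field of finite transcendence degree over $\C$.
\end{prop1}

Nagloo \cite{Nagloo} proved that the strongly minimal second Painlev\'e equations are geometrically trivial by showing that their self-correspondences are automorphisms. He related this to the conjecture that the proposition holds in every order. Freitag and Scanlon \cite{FS} refuted that conjecture with the autonomous third order equation of the $j$-function, and other arithmetic groups give further counterexamples \cite{CFN}. What can be said of an arbitrary trivial equation of higher order has remained unclear (cf. \cite{FLLN}). For instance, showing that correspondences are automorphisms does not give $\omega$-categoricity until one knows that there are only finitely many automorphisms.

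Our main result gives a positive geometric property shared by all trivial autonomous equations. We say that $(X,v)$ is \emph{of general type} if $X$ is birationally embedded by pluricanonical forms whose poles, on every birational model, are bounded by a fixed multiple of the poles of $v$ (Definition \ref{def:gt}). We only need the generic type to be minimal, which is weaker than strong minimality.

\begin{thm}\label{A}
Every minimal geometrically trivial vector field is of general type. In particular this holds for every minimal vector field of dimension at least two.
\end{thm}

The first consequence is the form in which the proposition above survives in higher order.

\begin{thm}\label{B}
Let $Y$ be a geometrically trivial strongly minimal set defined over $\C$.
\newline (i) $Y$ has only finitely many points in any finitely generated differential field extension of $\C$. In particular its group of birational symmetries is finite.
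\newline (ii) $Y$ is $\omega$-categorical if and only if the degrees $[\C\gen{y,z}:\C\gen{y}]$ are bounded as $y,z$ range over interalgebraic generic elements of $Y$.
\end{thm}

The second concerns Painlev\'e's search for equations defining new meromorphic functions. Say that $(X,v)$ has the \emph{Painlev\'e property} if the solutions with initial condition in some nonempty Euclidean open set are meromorphic on all of $\C$. The six Painlev\'e equations contain the independent variable explicitly. We show that something of the kind is unavoidable in every order.

\begin{thm}\label{C}
Let $(X,v)$ be any vector field with the Painlev\'e property. Then it is nonorthogonal to the constants. Thus either there is a nonconstant $f\in\C(X)$ with $v(f)=af+b$ for some $a,b\in\C$, or there is a dominant rational map from $X$ to a nonzero abelian variety taking $v$ to a translation invariant vector field. In particular no minimal vector field of dimension at least two has the Painlev\'e property.
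\end{thm}

The closest earlier results are the theorems of Guillot and Rebelo on surfaces (\cite{GR}, \cite{Guillot}) and the partial results of Rebelo and Reis on threefolds \cite{RR}.

Here is the strategy for Theorem \ref{A}. If it fails, then $X$ has big divisors $L$ compared with which the canonical divisor and the poles of $v$ are negligible. Minimality forces the sections of $L$ to have vanishing orders of the size predicted by the volume. We then form a Wronskian on $X\times X$, using many derivatives along $v\times v$ and few in the other directions. It vanishes to high order along the diagonal, and also along the translates of the diagonal by the flow of $v$ on one factor. This contradicts a zero estimate on $X$.

The idea of a jet determinant on $X\times X$ which vanishes too much along the diagonal comes from the recent proof of canonical nonvanishing (\cite{OpenAI}, see also \cite{Survey}). We use no result of those papers. The zero estimates adapt the methods of Philippon \cite{Philippon}, W\"ustholz \cite{Wustholz} and Ein, K\"uchle and Lazarsfeld \cite{EKL}, and the comparison of vanishing orders with the volume is in the spirit of \cite{AI}.

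Section 2 contains the definitions, the facts we quote and the zero estimates. Theorem \ref{A} is proved in Section 3, Theorem \ref{B} in Section 4 and Theorem \ref{C} in Section 5. In Section 6 we comment on nonautonomous equations, which are not covered by Theorems \ref{A} and \ref{B}.

\section{Preliminaries}

We work in a saturated model of $DCF_0$ containing $\C$ as a small subfield of its constants. A \emph{vector field} $(X,v)$ is a smooth irreducible complex projective variety $X$ of dimension $n\geq1$ together with a $\C$-derivation $v$ of $\C(X)$. A \emph{generic solution} in a differential field $F$ is a differential $\C$-embedding $\C(X)\to F$. The generic solutions realize a complete type over $\C$, and we call $(X,v)$ minimal, geometrically trivial, or orthogonal to the constants if this type is. The generic type of any strongly minimal set defined over $\C$ arises in this way.

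Concretely, $(X,v)$ is minimal if $tr.deg(F\gen{x}/F)\in\{0,n\}$ for every generic solution $x$ and every differential field $F\supseteq\C$. In this condition $\C$ may be replaced by any algebraically closed subfield over which $(X,v)$ is defined.

\begin{fct}\label{model} Let $(X,v)$ be a vector field with generic solution $x$.
\newline (i) If $(X,v)$ is minimal, then it is geometrically trivial if and only if it is orthogonal to the constants, and this always holds when $n\geq2$ (cf. \cite[\S5]{CFN}).
\newline (ii) If $(X,v)$ is orthogonal to the constants, then $(X\times X,v\times v)$ has no nonconstant rational first integral, and $\C\gen{x}^{alg}$ contains a tuple whose type over $\C$ is minimal and geometrically trivial (by the trichotomy and \cite[Ch.~2, \S5]{Pillay}).
\newline (iii) If $(X,v)$ is nonorthogonal to the constants, then one of the two alternatives in Theorem \ref{C} holds (\cite{JM}, \cite{KS}).
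\end{fct}

Let $w$ be a divisorial valuation of $\C(X)$, that is, the order along a prime divisor on some smooth model. Put $\rho(w)=0$ if $v$ preserves the valuation ring of $w$. Otherwise let $\rho(w)>0$ be the least integer such that $w(vf)\geq w(f)-\rho(w)$ for all $f$. Let $D_X=\sum\rho(\ord_E)E$, the sum being over the prime divisors of $X$. Then $v$ is a section of $T_X(D_X)$, and it maps $\cO_X(iD_X)$ into $\cO_X((i+1)D_X)$.

\begin{defn}\label{def:gt}
Let $R(m,b)$ be the space of rational $m$-canonical forms $\varpi$ on $X$ such that $w(\varpi)\geq-b\rho(w)$ for every divisorial valuation $w$. We say that $(X,v)$ is \emph{of general type} if for some $m,b\geq1$ the ratios of elements of $R(m,b)$ generate $\C(X)$.
\end{defn}

The space $R(m,b)$ is finite dimensional and depends only on the differential field $\C(X)$. It is essential that all models are used, since on a single model the polar divisor is often ample for trivial reasons.

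For the positivity of divisors we refer to \cite{Laz}. We write $N\leq N'$ if $N'-N$ is pseudo-effective. A curve class $\alpha$ is \emph{movable} if it is nonnegative on all effective divisors.

\begin{fct}[{\cite[Theorem 1.1 and \S2]{CP}}]\label{CP}
Take slopes with respect to a movable class on $X$.
\newline (i) Torsion free sheaves have Harder--Narasimhan filtrations. Both $\mu_{\max}$ and $\mu_{\min}$ are additive under reflexive tensor products, and $\mathrm{Hom}(\mathcal E,\mathcal F)=0$ if $\mu_{\min}(\mathcal E)>\mu_{\max}(\mathcal F)$.
\newline (ii) A foliation $\mathcal F\subseteq T_X$ with $\mu_{\min}(\mathcal F)>0$ has algebraic leaves.
\end{fct}

\subsection*{Linear series}
Let $k\subset\C$ be a countable algebraically closed field, $Y$ an irreducible projective variety of dimension $d\geq1$ over $k$, and $L$ a $\mathbb Q$-line bundle on $Y$ over $k$. By a \emph{linear series} we mean complex subspaces $V_m\subseteq H^0(Y,mL)$ defined over $k$, with $m$ running over the positive multiples of some integer, such that $V_mV_{m'}\subseteq V_{m+m'}$ and each $V_m$ maps $Y$ birationally onto its image. We always use local trivializations defined over $k$.

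An irreducible complex subvariety $W\subseteq Y$ is \emph{generic} if it contains a point $y$ which is generic in $Y$ over $k$. Let $W_m$ be its image under $V_m$, and put
\[\deg W=\sup_m\frac{\deg W_m}{m^{\dim W}},\qquad \tau(Y)=\sup\Big\{\frac{\mult_yS}{m}: 0\neq S\in V_m\Big\}.\]
Both are finite and positive, and the first quotient does not decrease when $m$ is replaced by a multiple. The number $\tau(Y)$ does not depend on $y$, as generic points are conjugate under $\mathrm{Aut}(\C/k)$. For the complete series of a big divisor $L$ we have $\deg Y=\vol(L)$ \cite[\S11.4]{Laz}.

If $\dim W>0$, the restrictions $V_m|_W$ form a linear series on $W$ over a larger countable field, and this defines $\tau(W)$. Generic subvarieties of $W$ are generic in $Y$, and their degree is the same in both.

Let $\cD$ be the space of derivations of $\C$ over $k$. It acts, through the coefficients, on each $V_m$ and on the local rings of $Y_\C$. Let $W$ be generic of codimension $c\geq1$, with local ring $(A,\fm)$, and let $N_W=(\fm/\fm^2)^*$. This is a vector space of dimension $c$ over $\C(W)$, and any derivation $\Theta$ of $A$ defines a vector $[\Theta]\in N_W$. An element $S\in\fm^j$ defines a form $P_S$ of degree $j$ on $N_W$, and the form defined by $\Theta S\in\fm^{j-1}$ is the derivative of $P_S$ in the direction $[\Theta]$.

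The ring $A$ is a localization of $k(Y)\otimes_k\C$. So in characteristic zero the map $\fm/\fm^2\to\Omega_{A/k(Y)}\otimes\C(W)=\Omega_{\C/k}\otimes\C(W)$ is injective. In other words,
\begin{equation}\label{span}
\text{the vectors $[\partial]$, $\partial\in\cD$, span $N_W$.}
\end{equation}

\begin{lem}\label{volume}
If $W$ is generic of codimension $c$, then $\deg Y\leq\binom dc\tau(Y)^c\deg W$.
\end{lem}
\begin{proof}
Choose $\partial_1,\ldots,\partial_c\in\cD$ giving a basis of $N_W$. Let $V_m^a\subseteq V_{am}$ be the span of the $a$-fold products, and filter it by the order of vanishing along $W$. This order is at most $am\tau(Y)$. The map $S\mapsto(\partial^\beta S|_W)_{|\beta|=j}$ embeds the $j$-th graded piece in a sum of $\binom{j+c-1}{c-1}$ copies of $V_m^a|_W$. Now compare the leading terms of the Hilbert polynomials as $a\to\infty$.
\end{proof}

Let $\xi\neq0$ be a rational vector field on $Y$ over $k$, and let $0<\lambda\leq1$. At a smooth point $y$ where $\xi$ is regular and nonzero, put
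\[\ord^\lambda_yf=\min_{i\geq0}\big(\lambda i+\mult_y\xi^if\big).\]
In analytic coordinates $(t,z_1,\ldots,z_{d-1})$ centred at $y$ with $\xi=\partial/\partial t$, this is the monomial valuation giving $t$ the weight $\lambda$ and each $z_j$ the weight $1$. In particular $\ord^1_y=\mult_y$. The field $\xi$ lowers $\ord^\lambda_y$ by at most $\lambda$. Any holomorphic vector field and any element of $\cD$ lowers it by at most $1$.

Now let $y$ be generic. Choose $\partial_0\in\cD$ such that $\partial_0(f(y))=(\xi f)(y)$ for all $f\in k(Y)$. Then $\partial_0+\xi$ commutes with $\xi$ and preserves the maximal ideal of $y$, so it does not lower $\ord_y^\lambda$. Hence $\partial_0$ lowers $\ord^\lambda_y$ by at most $\lambda$.

\begin{prop}\label{zero}
Suppose that $\lambda=1$, or that $\xi$ has no nonconstant rational first integral. Let $0\neq S\in V_m$ and $\sigma=\ord^\lambda_yS$, with $y$ generic. Then there is a generic $W\subset Y$ of codimension $c\geq1$ such that
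\begin{equation}\label{obstruction}
\Big(\frac{\sigma}{(d+1)m}\Big)^c\deg W\leq\lambda\deg Y.
\end{equation}
Consequently $\sigma\leq d(d+1)\lambda^{1/d}\,m\,\tau(Y)$.
\end{prop}
\begin{proof}
The last assertion follows from \eqref{obstruction} and Lemma \ref{volume}. We may assume $\sigma>0$, and we put $\gamma=\sigma/(d+1)$. Give $\partial_0$ the weight $\lambda$ and all other elements of $\cD$ the weight $1$. Let $I_h$ be the ideal generated by the sections obtained from $S$ by applying a word in $\cD$ of weight at most $h$. These sections lie in $V_m$, and they vanish at $y$ if $h<\sigma$.

The zero sets of $I_0,I_\gamma,\ldots,I_{d\gamma}$ decrease, and their dimensions at $y$ lie between $0$ and $d-1$. So two consecutive ones, say those of $I=I_h$ and $I_{h+\gamma}$, have a common component $W$ through $y$. In the local ring $(A,\fm)$ of $W$ the ideal $I$ is $\fm$-primary, and every word of weight at most $\gamma$ maps $I$ into $\fm$.

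Suppose $\lambda<1$. We claim that $[\partial_0]\neq0$ in $N_W$. Otherwise the ideal of $W$ in $k(Y)\otimes_k\C$ is nonzero and $\partial_0$-stable, so it is generated by elements of $k(Y)\otimes_k\ker\partial_0$. Evaluating at $y$, we find that $k(y)$ and $\ker\partial_0$ are not linearly disjoint over $k$. But $k(y)$ is a differential subfield of $(\C,\partial_0)$ whose constants are $k$, because $\xi$ has no first integral. Such a subfield is always linearly disjoint from $\ker\partial_0$ over its constants. This proves the claim.

By \eqref{span} we can choose $c$ elements of $\cD$ giving a basis of $N_W$, with $\partial_0$ among them if $\lambda<1$. Apply them in a fixed order to define
\[A\to\C(W)[[T_1,\ldots,T_c]],\qquad f\mapsto\sum_\beta(\partial^\beta f\bmod\fm)\,T^\beta/\beta!.\]
This is a ring homomorphism which induces an isomorphism on completions. It maps $I$ into the ideal of monomials of weight greater than $\gamma$. So the Samuel multiplicity satisfies $e(I)\geq\gamma^c/\lambda$.

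Finally $I^a$ is generated by elements of $V_{am}$. Intersecting $Y_{am}$ with $c$ general combinations of them, B\'ezout's inequality \cite[\S12.3]{Fulton} gives $a^ce(I)\deg W_{am}\leq\deg Y_{am}$. Dividing by $(am)^d$ and letting $a$ vary gives \eqref{obstruction}.
\end{proof}

\begin{lem}\label{stair}
Let $y$ be generic and $\lambda<1$. Order the monomials $t^iz^\beta$ by weight and then lexicographically. Let $\Gamma\subset\mathbb N^d$ be the set of exponents of the least monomials of the nonzero elements of $V_m$. Then $|\Gamma|=\dim V_m$, and $\Gamma$ is stable under lowering any coordinate.
\end{lem}
\begin{proof}
The first assertion is linear algebra. The derivation $\partial_0$ acts on $\C[[t,z]]$ as $-\partial/\partial t$ plus an operator which does not lower weights. By \eqref{span} for $W=\{y\}$, there is $\partial_j\in\cD$ with $[\partial_j]=[\partial/\partial z_j]$. It acts as $\partial/\partial z_j$ plus an operator lowering weights by at most $1-\lambda$. So applying $\partial_0$ or $\partial_j$ to an element of $V_m$ lowers the corresponding coordinate of its least exponent by one, provided that coordinate is positive.
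\end{proof}

\section{Geometric triviality and general type}

In this section $(X_0,v)$ is minimal and geometrically trivial of dimension $n$, and $H_0$ is an effective very ample divisor on $X_0$. Let $X\to X_0$ be any birational morphism with $X$ smooth and projective, and let $s\geq1$ be any integer. We write $H$ for the pullback of $H_0$, and
\[K=K_X,\qquad D=D_X,\qquad B=K+2n^2D.\]
We choose $k$ so that all these are defined over $k$. The letters $C,C_1,C_2$ denote positive constants which depend only on $(X_0,v,H_0)$, \emph{and not on $X$ or $s$}. The value of $C$ may change from line to line.

\begin{lem}\label{slope}
For every movable class $\alpha$ we have $\mu_{\max}(\Omega^1_X)\leq\max(0,B\cdot\alpha)$.
\end{lem}
\begin{proof}
Let $T_1\subset\cdots\subset T_q=T_X$ be the Harder--Narasimhan filtration, with slopes $\mu_1>\cdots>\mu_q$. Then $\mu_{\max}(\Omega^1_X)=-\mu_q$, so we may assume $\mu_q<0$.

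Suppose that $\mu_i>0$, so that $i<q$. Since $2\mu_i>\mu_{i+1}$, the sheaf $T_i$ is closed under the Lie bracket. Its leaves are algebraic by Fact \ref{CP}, so its first integrals form a subfield of $\C(X)$ of transcendence degree strictly between $0$ and $n$. By minimality this subfield is not stable under $v$. Hence $[v,\cdot\,]$ induces a nonzero $\cO_X$-linear map $T_i\to(T_X/T_i)(2D)$, and $\mu_i\leq\mu_{i+1}+2D\cdot\alpha$.

It follows that $\mu_1\leq2nD\cdot\alpha$. Summing the slopes with their ranks, we get $-K\cdot\alpha\leq\mu_q+2n^2D\cdot\alpha$.
\end{proof}

We do not know that $B$ is pseudo-effective, so the polarization has to be chosen with some care.

\begin{lem}\label{polar}
There is a rational $\theta\in[0,1]$ such that $L=H+s(D+\theta B)$ is big and has the following property. If $a,b,e\geq0$ and $aL+bD+eB$ is pseudo-effective, then
\[aL+bD+eB\leq3\big(a+\max(b,e)/s\big)L.\]
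\end{lem}
\begin{proof}
Put $L_u=H+s(D+uB)$. The divisor $L_0$ is big, and the $u\in[0,1]$ for which $L_u$ is pseudo-effective form an interval $[0,u_1]$. Take a rational $\theta\in[u_1/3,u_1/2]$. Then $L=L_\theta$ is big. For $u\in[0,u_1]$, it is a convex combination of $L_u$ and one of $L_0,L_{u_1}$, in which $L_u$ has weight at least $1/3$. So $L_u\leq3L$.

Now let $a'=\max(b,e)/s$. Adding the effective divisor $a'H+(a's-b)D$ to $aL+bD+eB$ gives $(a+a')L_u$ for some $u\in[0,1]$, and the lemma follows.
\end{proof}

We use the complete linear series $V_m=H^0(X,mL)$, and we write $\tau=\tau(X)$. Pushing divisors forward to $X_0$ and intersecting with $H_0^{n-1}$ gives
\begin{equation}\label{crude}
\tau\leq Cs.
\end{equation}

\begin{rmk}\label{convert}
Let $N$ be a line bundle over $k$ with $N\leq3aL$, where $a>0$ is rational. Then $4aL-N$ is big. So for some $l$ there is a nonzero section $G$ over $k$ such that $S^lG\in V_{4al}$ for every section $S$ of $N$. As $G$ vanishes at no generic point, all our bounds on vanishing orders for $V_m$ apply to sections of $N$ with $4a$ in place of $m$. By continuity the same holds for real $a$.
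\end{rmk}

\begin{lem}\label{tensors}
For integers $0\leq i,j\leq2ms$ we have
\[h^0\big(X,\Sym^j\Omega^1_X(2mL+iD)\big)\leq(j+1)^{n-1}(2^{n+5}m\tau+1)^n.\]
\end{lem}
\begin{proof}
Put $M=2mL+iD$, and let $S$ be a nonzero section vanishing to order $\nu$ at a generic point $x$. It is enough to show that $\nu\leq2^{n+5}m\tau$.

Let $\mathcal F_q\subseteq\Sym^{qj}\Omega^1_X(qM)$ be the subsheaf generated by the global sections, and let $r_q$ be its rank. It is defined over $k$, so it is a subbundle near $x$. As $1\leq r_q\leq(qj+1)^{n-1}$, there is $q$ with $r_{2q}\leq2^nr_q$. Multiply $r_q$ generically independent sections of $\mathcal F_q$ by $S^q$, and complete them to $r_{2q}$ generically independent sections of $\mathcal F_{2q}$. Their wedge product is a nonzero section of $\det\mathcal F_{2q}$ of multiplicity at least $qr_q\nu$ at $x$.

Put $N=\det\mathcal F_{2q}/(2qr_{2q})$. By Lemma \ref{slope}, $N\cdot\alpha\leq M\cdot\alpha+j\max(0,B\cdot\alpha)$ for every movable $\alpha$. So the segment $\{M+eB-N:0\leq e\leq j\}$ cannot be separated from the pseudo-effective cone, and $0\leq N\leq M+eB$ for some $e\in[0,j]$. Lemma \ref{polar} gives $N\leq12mL$. By Remark \ref{convert}, $qr_q\nu\leq2qr_{2q}\cdot16m\tau$, as required.
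\end{proof}

The next proposition is where minimality is mainly used.

\begin{prop}\label{nogap}
$\tau^n\leq C\vol(L)$.
\end{prop}
\begin{proof}
Let $W\subset X$ be generic of codimension $c$, with $0<c<n$, and suppose that $\tau(W)\leq s/8$. Choose $\partial_1,\ldots,\partial_c\in\cD$ giving a basis of $N_W$, and write $[v]=\sum\phi_i[\partial_i]$ with $\phi_i\in\C(W)$.

The $\phi_i$ are not all constant. Otherwise $v-\sum\phi_i\partial_i$ induces a derivation of $\C(W)$ which preserves $\C$ and extends $v$ on $k(X)$. This gives a generic solution over $k$ of transcendence degree $n-c$ over a differential field, contrary to minimality.

Let $x$ be a generic point of $W$ over a countable field of definition of $W$ and the $\phi_i$. Put $\Theta=v-\sum\phi_i(x)\partial_i$. Then $[\Theta]=\sum(\phi_i-\phi_i(x))[\partial_i]$ is nonzero, and $\Theta^i(\cO_X)\subseteq\cO_X(iD)$.\\

\noindent{\bf Claim 1:} Let $S\in V_m$ have order $j$ along $W$. If the $q$-th derivative of $P_S$ in the direction $[\Theta]$ is nonzero, then $q\leq16m\tau(W)$.\\
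{\em Proof:} We may assume $q\geq1$. Replacing $S$ by a suitable $\partial^\beta S$ with $|\beta|=j-q$, we may also assume that $j=q$ and that
\[P:=\frac{\Theta^qS}{q!}\Big|_W=\sum_{|\beta|=q}\frac{\partial^\beta S}{\beta!}\Big|_W(\phi-\phi(x))^\beta\]
is nonzero. Clearly $\mult_xP\geq q$.

Take $0\neq T\in V_m$ defined over $k$. In a local trivialization put $S(t)=\sum\Theta^i(S)t^i/i!$, and define $T(t)$ likewise. Let $\Sigma$ be the determinant of the coefficients of $1,t,\ldots,t^{2q-1}$ in the $2q$ series
\[T(t),\ tT(t),\ \ldots,\ t^{q-1}T(t),\quad S(t),\ tS(t),\ \ldots,\ t^{q-1}S(t).\]
A change of trivialization by a unit $g$ multiplies all these series by $g(t)$, and so multiplies $\Sigma$ by $g^{2q}$. Each term of $\Sigma$ involves exactly $q^2$ applications of $\Theta$. Hence $\Sigma$ is a global section of $2qmL+q^2D$.

On $W$ we have $S(t)=Pt^q+\cdots$, so the matrix is triangular and $\Sigma|_W=(T|_W)^qP^q$. By Lemma \ref{polar} and Remark \ref{convert},
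\[q^2\leq\mult_x(\Sigma|_W)\leq4(2qm+q^2/s)\tau(W)\leq8qm\tau(W)+q^2/2.\]
This proves the claim.\\

\noindent{\bf Claim 2:} $\vol(L)\leq16\,n!\,\tau^{c-1}\tau(W)\deg W$.\\
{\em Proof:} We refine the count in Lemma \ref{volume}. Put $Q=16am\tau(W)$. By Claim 1, the leading forms of degree $j$ of elements of $V_m^a$ lie in the $\C(W)$-space of forms of degree at most $Q$ in the direction $[\Theta]$. Let $r_j$ be the dimension of this space. An element of it is determined by a suitable fixed set of $r_j$ of its coefficients with respect to the basis $[\partial_i]$. So the $j$-th graded piece of $V_m^a$ embeds in $r_j$ copies of $V_m^a|_W$. As
\[\sum_{j\leq am\tau}r_j\leq(Q+1)(am\tau+1)^{c-1},\]
the claim follows on letting $a\to\infty$.\\

We now construct a strictly decreasing chain of generic subvarieties $W$, starting with $X$, each of which satisfies
\begin{equation}\label{tight}
\tau^{\operatorname{codim}W}\deg W\leq C\vol(L).
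\end{equation}
Let $W$ satisfy \eqref{tight} and have positive dimension. Then $\tau(W)\geq\tau/C$. Indeed this is trivial if $W=X$, it follows from \eqref{crude} if $\tau(W)>s/8$, and otherwise it follows from Claim 2 and \eqref{tight}. Apply Proposition \ref{zero} on $W$, with $\lambda=1$ and a section of multiplicity at least $m\tau(W)/2$. We get a generic $W'\subsetneq W$ which satisfies \eqref{tight} with a larger constant. After at most $n$ steps we reach a point, which has degree $1$.
\end{proof}

We come to the main step, which reverses \eqref{crude}.

\begin{prop}\label{main}
$\tau\geq s/C$.
\end{prop}
\begin{proof}
Put $\lambda=\tau/s$. We may assume $\lambda<1$. Let $Z=X\times X$, let $v_1,v_2$ be the copies of $v$ on the two factors, and put $\xi=v_1+v_2$. By Fact \ref{model}, neither $v$ nor $\xi$ has a nonconstant rational first integral. We give $Z$ the linear series $U_m=V_m\otimes V_m$. Taking bases of $V_m$ with linearly independent initial forms at the two points, one sees that $\tau(Z)\leq2\tau$. Throughout, $m$ is large and divisible, depending on $X$ and $s$.\\

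\noindent{\bf Claim 1:} Let $z\in Z$ be generic. There is $\kappa\leq Cm\tau\lambda^{1/2n}$ such that $U_m$ surjects onto
\[J_z=\cO_{Z,z}/\{f:\ord^\lambda_zf\geq\kappa\},\]
and such that $r=\dim J_z\geq(m\tau)^{2n}/C$.\\
{\em Proof:} By Proposition \ref{zero}, the nonzero elements of $U_m$ have $\ord_z^\lambda\leq h$, where $h=C_1m\tau\lambda^{1/2n}$. So the set $\Gamma$ of Lemma \ref{stair} lies in the box $[0,h/\lambda]\times[0,h]^{2n-1}$, whose volume is $(C_1m\tau)^{2n}$. By Proposition \ref{nogap}, $|\Gamma|=(\dim V_m)^2\geq(m\tau)^{2n}/C$.

Thus $\Gamma$ contains a fixed proportion of the lattice points of the box. So for a small enough constant $\epsilon>0$, it contains a point $(i,\beta)$ with $\lambda i\geq\epsilon h$ and all $\beta_j\geq\epsilon h$. By Lemma \ref{stair} it then contains every exponent of weight less than $\kappa=\epsilon h$. This gives the surjectivity, and $r\geq\kappa^{2n}/((2n)!\,\lambda)$.\\

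Choose $S_1,\ldots,S_r\in U_m$, defined over $k$, which map to a basis of $J_z$. Let $\eta_1,\ldots,\eta_n$ be a local frame of the tangent bundle of the first factor, and let $v_2,\eta_{n+1},\ldots,\eta_{2n-1}$ be one of the second. Consider the $r\times r$ determinant
\[\cW=\det\big(\xi^i\eta^\beta S_p\big),\qquad\lambda i+|\beta|<\kappa,\quad1\leq p\leq r.\]
At any point $z'$ where $\xi,\eta_1,\ldots,\eta_{2n-1}$ is a frame, the operators $\xi^i\eta^\beta$ give a basis of the dual of $J_{z'}$. So $\cW\neq0$, and near such a point a holomorphic change of frames multiplies $\cW$ by a unit.

Fix a generic point $y\in X$. With frames defined over $k$, the determinant $\cW$ is defined over $k$. So its restriction $\cW_y$ to $X\times\{y\}$ is nonzero. We bound $\ord^\lambda_y\cW_y$, taken with respect to $v$, from both sides.\\

\noindent{\bf Claim 2:} $\ord^\lambda_y\cW_y\leq Crm\tau\lambda^{1/n}$.\\
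{\em Proof:} Keep the frame on the second factor fixed. Changing the trivialization of $mL$ on the first factor by a unit $g$ multiplies $\cW$ by $g^r$. Changing $\eta_1,\ldots,\eta_n$ by a matrix $G\in GL_n(\cO_X)$ changes the operators by a block triangular matrix whose diagonal blocks are symmetric powers of $G$. This multiplies $\cW$ by $(\det G)^e$ for a fixed integer $0\leq e\leq r\kappa$. Finally $\xi^i$ creates poles bounded by $iD$. Hence $\cW_y$ is a global section of $rmL+bD+eK$, with $b\leq r\kappa/\lambda$.

As $K\leq B$ and $\lambda s=\tau$, Lemma \ref{polar} bounds this divisor by $3r(m+\kappa/\tau)L$. The claim follows from Remark \ref{convert} and Proposition \ref{zero} on $X$.\\

For the lower bound let $\Delta\subset Z$ be the diagonal, let $\cO$ be the ring of holomorphic germs at $(y,y)$, and let $u$ be a new variable. For $f\in\cO$ and $F=\sum F_iu^i\in\cO[[u]]$ put
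\[f^\sharp=\sum_i v_1^i(f)\,u^i/i!,\qquad\nu(F)=\min_i\big(\lambda i+\ord_\Delta F_i\big).\]
Then $f\mapsto f^\sharp$ is a ring homomorphism and $\nu$ is a valuation. Let $M$ be the free $\C[[u]]$-module with basis $S_1^\sharp,\ldots,S_r^\sharp$. For $1\leq\sigma\leq m\tau$ let $M'=\{F\in M:\nu(F)\geq2\sigma\}$.\\

\noindent{\bf Claim 3:} $\dim_\C M/M'\leq C_2\,\sigma^{n+1}(m\tau)^n/\lambda$.\\
{\em Proof:} Let $F\in M$ have $\nu(F)=c$. For each $(i,j)$ with $\lambda i+j=c$, take the term of degree $j$ of $F_i$ along $\Delta$. These terms are not all zero. We check that they are global sections of $\Sym^j\Omega^1_X(2mL+iD)$ on $\Delta\cong X$.

Each $F_i$ is a rational function. A change of trivialization by a unit $g$ multiplies $F$ by $g^\sharp$. As $\nu(g^\sharp-g)>0$, it multiplies the terms in question by $g|_\Delta$. In a trivialization near any point of $\Delta$, the function $F_i$ is a linear combination of the $v_1^{i'}S_p$ with $i'\leq i$, so its poles are bounded by $iD\times X$. This proves the assertion.

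So $\dim M/M'$ is at most the sum of $h^0(\Sym^j\Omega^1_X(2mL+iD))$ over $\lambda i+j<2\sigma$. For these indices $i,j\leq2ms$, and Lemma \ref{tensors} gives the claim.\\

\noindent{\bf Claim 4:} There is a constant $\delta>0$ such that $\ord^\lambda_y\cW_y\geq r(\delta m\tau-\kappa)$.\\
{\em Proof:} By the theory of elementary divisors, $M$ has a basis $F^{(1)},\ldots,F^{(r)}$ such that $u^{d_p}F^{(p)}\in M'$ and $\sum d_p=\dim M/M'$. Hence
\[\sum_p\nu(F^{(p)})\geq2\sigma r-\lambda\dim M/M'\geq2\sigma r-C_2\,\sigma^{n+1}(m\tau)^n.\]
Take $\sigma=\delta m\tau$. Since $r\geq(m\tau)^{2n}/C$, the right hand side is at least $\sigma r$ if the constant $\delta$ is small enough.

Now compute $\cW$ with the coordinate frames of a chart at $y$ in which $v$ is a coordinate vector field. The operators $\xi^i\eta^\beta$ then commute with $\sharp$. So $\cW^\sharp$ equals $\det(\xi^i\eta^\beta F^{(p)})$ up to a unit of $\C[[u]]$. As $\xi$ is tangent to $\Delta$, each operator lowers $\nu$ by at most $|\beta|<\kappa$. Therefore
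\[\ord^\lambda_y\cW_y\geq\nu(\cW^\sharp)\geq\sigma r-\kappa r,\]
which is the claim.\\

Claims 1, 2 and 4 give $\delta\leq C\lambda^{1/2n}+C\lambda^{1/n}$. So $\lambda\geq1/C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Propositions \ref{nogap} and \ref{main}, $\vol(L)\geq s^n/C$. Fix $X$ and let $s\to\infty$. By continuity of the volume, there is $\theta\in[0,1]$ with $\vol(D+\theta B)\geq1/C$.

By Fujita approximation there is, on some modification of $X$, an ample $\mathbb Q$-divisor $P\leq D+\theta B$ with $P^n\geq1/C$. We have $P\cdot H^{n-1}\leq(D+\theta B)\cdot H^{n-1}\leq C$, because the middle term can be computed on $X_0$. The Hodge inequalities then give $P^{n-1}\cdot H\leq C$. By Siu's criterion \cite[Theorem 2.2.15]{Laz}, $D+\theta B-2\epsilon H$ is big for some $\epsilon\in(0,1]$ independent of $X$.

Choose $a\geq1$ such that $K_{X_0}+aH_0$ is effective. Then so is $K+aH$. Adding $(\epsilon/a)(K+aH)$, we see that $(\theta+\epsilon/a)K+(1+2n^2)D-\epsilon H$ is big. Since $\epsilon/a\leq\theta+\epsilon/a\leq2$, there is an integer $c\geq1$, independent of $X$, such that $K+cD-(\epsilon/2)H$ is big.

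Choose $m$ with $(m-1)\epsilon/2\geq n+1$, and put $b=(m-1)c$. The divisor $N=(m-1)(K+cD)-(n+1)H$ is big. By Nadel vanishing \cite[Theorem 11.2.12]{Laz}, the function
\[l\mapsto h^0\big(X,\cO_X(K+N+lH)\otimes\mathcal J(\|N\|)\big),\qquad l\geq0,\]
is a polynomial of degree at most $n$. It is nonzero because $H$ is big, so it is nonzero for some $l\leq n$. Hence
\[H^0(X,mK_X+bD_X-H)\neq0.\]

The integers $m$ and $b$ do not depend on $X$. As $X$ runs over the directed set of smooth models above $X_0$, these spaces form a decreasing family of nonzero subspaces of a finite dimensional space. So they contain a common form $\varpi\neq0$. If $f_0,\ldots,f_q\in\C(X_0)$ is a basis of $H^0(X_0,\cO(H_0))$, then
\begin{equation}\label{forms}
f_0\varpi,\ldots,f_q\varpi\in R(m,b),
\end{equation}
and the theorem is proved.
\end{proof}

\section{Finiteness and $\omega$-categoricity}

\begin{prop}\label{finite}
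A minimal geometrically trivial vector field $(X,v)$ has only finitely many generic solutions in any finitely generated differential field extension $F$ of $\C$.
\end{prop}
\begin{proof}
Every differential subextension of $F/\C$ is finitely generated \cite[Ch.~II, \S11]{Kolchin}. So we may assume that $F$ is generated by finitely many generic solutions, and hence that it is the function field of a vector field $(Y,v_Y)$. Generic solutions in $F$ are then dominant rational maps $\pi:Y\dashrightarrow X$ taking $v_Y$ to $v$.

Let $E$ be a prime divisor of $Y$. The valuation $\ord_E\circ\pi^*$ is either trivial or equal to $ew$, with $w$ divisorial and $e\geq1$. In the second case the definition of $\rho$ gives $e\rho(w)\leq\rho(\ord_E)$. It follows that $\pi^*$ maps $R(m,b)$ into $H^0(Y,\mathcal E)$, where $\mathcal E=(\Omega^n_Y)^{\otimes m}(bD_Y)$ does not depend on $\pi$.

Embed $\mathcal E$ in a direct sum of copies of a line bundle $\mathcal A$. By \eqref{forms}, each $\pi$ is given by a $(q+1)$-tuple of sections of $\mathcal A$. The tuples which define dominant maps to $X$ taking $v_Y$ to $v$ form a constructible set.

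Suppose there are infinitely many $\pi$. Then there is a nonconstant family of them parametrized by an irreducible curve $T$. This is a generic solution $x$ in $\C(Y\times T)$, where the elements of $\C(T)$ are constants, and $x$ is not algebraic over $F$. By minimality $x$ is independent from $F$ over $\C$. So $(X,v)$ is nonorthogonal to the constants, contradicting Fact \ref{model}.
\end{proof}

Recall that a geometrically trivial strongly minimal set $Y$ defined over $\C$ is $\omega$-categorical if and only if $Y\cap\C\gen{y}^{alg}$ is finite for a generic $y\in Y$.

\begin{proof}[Proof of Theorem \ref{B}]
The nongeneric points of $Y$ are tuples of constants. The tuples of constants form a definable subset of $Y$ which omits the generic points, so it is finite. Hence (i) follows from Proposition \ref{finite}.

In (ii), $\omega$-categoricity clearly bounds the degrees. Conversely, suppose they are bounded, and let $y\in Y$ be generic. Let $G$ be the group of differential automorphisms of $\C\gen{y}^{alg}$ over $\C$, and let $U$ be the stabilizer of $y$. The generic points of $Y$ in $\C\gen{y}^{alg}$ form the orbit $Gy$. By hypothesis the indices
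\[[U:U\cap gUg^{-1}]=[\C\gen{y,gy}:\C\gen{y}]\]
are bounded. By the theorem of Schlichting and Bergman--Lenstra \cite{BL}, there is a normal subgroup $N$ of $G$ such that $N\cap U$ has finite index in both $N$ and $U$.

Let $F$ be the fixed field of $N$. It is a $G$-stable differential field contained in a finite extension of $\C\gen{y}$, and $y$ is algebraic over it. So $F$ is the function field of a minimal geometrically trivial vector field. By Proposition \ref{finite}, $G$ acts on $F$ through a finite group. Hence $y$ is algebraic over the fixed field of $G$, and $Gy$ is finite.
\end{proof}

\section{Geometric triviality and the Painlev\'e property}

We first treat the minimal case, using Nevanlinna theory averaged over the initial conditions.

\begin{prop}\label{nopainleve}
A minimal geometrically trivial vector field $(X,v)$ does not have the Painlev\'e property.
\end{prop}
\begin{proof}
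Suppose it does, and take forms $f_i\varpi$ as in \eqref{forms}. Choose a coordinate ball $\mathbb B'\subset X$ on which $v$ and the $f_i$ are regular and whose solutions extend to holomorphic maps $\C\to X$. Let $\mathbb B$ be a smaller concentric ball, and write $\Phi(x,t)=\phi_t(x)$ for the flow. By Rothstein's theorem \cite{Rothstein}, a meromorphic function near $\mathbb B'\times\{0\}$ which extends meromorphically to each line $\{x\}\times\C$ extends meromorphically to $\mathbb B'\times\C$. So $\Phi$ is meromorphic on $\mathbb B'\times\C$.\\

\noindent{\bf Claim 1:} The forms $\Phi^*(f_i\varpi)$ are holomorphic.\\
{\em Proof:} Let $\Sigma\subset\mathbb B'\times\C$ be an irreducible hypersurface, and consider the valuation $\ord_\Sigma\circ\Phi^*$ of $\C(X)$. Its ring is stable under $v$, since $\Phi^*(vf)=\partial_t\Phi^*f$. On any smooth model, take a generator of the canonical bundle at the centre of this valuation. Its pullback has finite nonnegative order along $\Sigma$, and this order drops when we blow up a centre of codimension at least two. So the valuation is trivial, or a multiple of a divisorial valuation $w$ with $\rho(w)=0$. In both cases $\Phi^*(f_i\varpi)$ has no pole along $\Sigma$.\\

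Write $\langle\cdot\rangle_r$ for the average over $x\in\mathbb B$ and $|t|=r$. Let $T(r)$ be the average over $x\in\mathbb B$ of the Cartan characteristic of the curve $t\mapsto\phi_t(x)$ in $\mathbb P^q$. It tends to infinity. For a volume density $\mu$ and an effective divisor $E$ on a smooth model of $X$, put
\[a_r(\mu)=\big\langle\log(\phi_t^*\mu/|dx|^2)\big\rangle_r,\qquad p_r(E)=\big\langle-\log|s_E\circ\Phi|^2\big\rangle_r.\]
Here $|dx|^2$ is Lebesgue measure on $\mathbb B$, and $|s_E|\leq1$ is the norm of the canonical section of $\cO(E)$ in a smooth metric. We need three estimates.

First, $0\leq p_r(E)\leq O(T(r))$ by the first main theorem.

Second, if $\mu$ has finite mass then $a_r(\mu)\leq O(1)$. Indeed, by uniqueness of solutions, $\phi_t$ is injective outside a null set for almost all $t$. So $\int_{\mathbb B}\phi_t^*\mu$ is at most the mass of $\mu$, and we use the concavity of the logarithm.

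Third, let $\mu_0=(\sum|f_i\varpi|^2)^{1/m}$. By Claim 1, the functions $\phi_t^*(f_i\varpi)/(dx)^m$ are holomorphic homogeneous coordinates for $\Phi$. So Jensen's formula gives $2T(r)\leq m\,a_r(\mu_0)+O(1)$.

By Borel's growth lemma there is a sequence of radii $r\to\infty$ with $T(r+r/T(r))\leq2T(r)$. We take limits along a nonprincipal ultrafilter on this sequence. By a \emph{pair} $(X',\Delta')$ we mean a smooth model with a reduced simple normal crossing divisor. Choose a smooth volume form $\mu'$ on $X'$ and put
\[a(X',\Delta')=\lim\frac{a_r(\mu'/|s_{\Delta'}|^2)}{T(r)},\qquad p(E)=\lim\frac{p_r(E)}{T(r)}.\]
The density $\mu'/|s_{\Delta'}|^{2-\epsilon}$ has finite mass for every $\epsilon>0$, so $a(X',\Delta')\leq0$. On the other hand, the poles of the $f_i\varpi$ on $X'$ are bounded by $bD_{X'}$. So the third estimate gives
\begin{equation}\label{ineq}
2\leq m\,a(X',\Delta')+b\,p(D_{X'})\leq b\,p(D_{X'})
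\end{equation}
for every pair. In particular $a(X',\Delta')$ is finite. The next claim contradicts \eqref{ineq}.\\

\noindent{\bf Claim 2:} For every $\epsilon>0$ there is a smooth model $X''$ with $p(D_{X''})\leq\epsilon$.\\
{\em Proof:} Choose a pair $(X',\Delta')$ for which $a(X',\Delta')$ is within $\epsilon$ of its supremum over all pairs. Choose finitely many rational functions $g_i$ such that, near each point of $X'$, some of the forms $dg_i/g_i$ are a basis of $\Omega^1_{X'}(\log\Delta')$. Put $h_i=v(g_i)/g_i$.

Take a pair $(X'',\Delta'')$ with a morphism $\pi:X''\to X'$ such that each $h_i$ is a morphism $X''\to\mathbb P^1$. We also require $\Delta''$ to contain $\pi^{-1}(\Delta')$, the exceptional divisors, and the poles of the $h_i$. Let $P$ be the sum of the polar divisors of the $h_i$, and let
\[E=K_{X''}+\Delta''-\pi^*(K_{X'}+\Delta').\]
This is the divisor of the determinant of $T_{X''}(-\log\Delta'')\to\pi^*T_{X'}(-\log\Delta')$. It is effective and supported in $\Delta''$. We have $a(X'',\Delta'')=a(X',\Delta')+p(E)$, so $p(E)\leq\epsilon$.

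Now $v$ is a section of $\pi^*T_{X'}(-\log\Delta')(P)$. By Cramer's rule it is a section of $T_{X''}(-\log\Delta'')(P+E)$. Hence $P+E-D_{X''}$ is an effective divisor, and it remains to show that $p(P)=0$.

By the lemma on the logarithmic derivative in the form of \cite{GG}, a meromorphic function $g$ with $g(0)=1$ satisfies
\[\frac1{2\pi}\int_0^{2\pi}\log^+\Big|\frac{g'}{g}(re^{i\vartheta})\Big|\,d\vartheta\leq\log^+\Big(\frac{T(r',g)}{r}\cdot\frac{r'}{r'-r}\Big)+6\qquad(r<r').\]
Apply this to $g(t)=g_i(\phi_t(x))/g_i(x)$ with $r'=r+r/T(r)$, and average over $x$. The average of $T(r',g)$ is $O(T(r))$. By concavity of the logarithm, $p_r(P)=O(\log T(r))$, and so $p(P)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Fact \ref{model} it is enough to prove the first assertion. Suppose that $(X,v)$ has the Painlev\'e property and is orthogonal to the constants. Let $x$ be a generic solution, and take $y\in\C\gen{x}^{alg}$ as in Fact \ref{model}(ii). Replace $y$ by a code for the set of those of its conjugates over $\C\gen{x}$ which are interalgebraic with it over $\C$. Its type is still minimal and trivial, and now its distinct conjugates are pairwise independent over $\C$.

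Let $(Y,v_Y)$ be a vector field with function field $\C\gen{y}$. The conjugates of $y$ are the branches $\pi_1,\ldots,\pi_l$ of a multivalued algebraic map from $X$ to $Y$ taking $v$ to $v_Y$. There is a dense Zariski open set $X^\circ\subseteq X$ over which the branches are unramified and both vector fields are regular, and on which each $\pi_i$ and each $(\pi_i,\pi_j)$ with $i\neq j$ is a submersion. Let $\mathbb B\subset X^\circ$ be a ball whose solutions are meromorphic on $\C$.

For $z\in\mathbb B$, the solution $t\mapsto\pi_1(\phi_t(z))$ of $v_Y$ can be continued along every path avoiding the discrete set where $\phi_t(z)\notin X^\circ$. At the points of that set its singularities are algebraic. Suppose that continuation along some loop turns $\pi_1$ into $\pi_j$, with $j\neq1$. The same then happens for all $z'$ near $z$. By uniqueness of solutions of $v_Y$, the point $\pi_j(z')$ is determined by $\pi_1(z')$. This is impossible, as $(\pi_1,\pi_j)$ is a submersion.

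So these solutions are single valued, and hence meromorphic on $\C$. As $\pi_1(\mathbb B)$ is open, $(Y,v_Y)$ has the Painlev\'e property. This contradicts Proposition \ref{nopainleve}.
\end{proof}

\section{Further comments}

Theorem \ref{B}(i) cannot be extended to fields of finite transcendence degree, because the Hecke translates of a solution of the equation of the $j$-function are all algebraic over it \cite{FS}. By Theorem \ref{B}(ii), every autonomous counterexample to $\omega$-categoricity resembles this one in having correspondences of unbounded degree. In particular, for a trivial autonomous equation, the property established for $P_{II}$ in \cite{Nagloo}, that all correspondences are automorphisms, already implies $\omega$-categoricity. We do not prove the unimodularity conjecture of \cite{Nagloo}.

Theorem \ref{A} is false for nonautonomous equations. A Painlev\'e equation over $\C(t)$ is regular on Okamoto's surface outside an anticanonical divisor, and that divisor supports no big divisor. Our proof breaks down in Proposition \ref{main}, which uses the flow of $v$ on one factor of $X\times X$. Over a nonconstant differential field only the diagonal derivation exists. Nevertheless we expect the finiteness statement to hold in general.

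\begin{con}
A geometrically trivial minimal type over a differential field $F$ has only finitely many realizations in any finitely generated differential field extension of $F$.
\end{con}

\end{document}
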